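# How fast can a zero mode decay? Quantitative unique continuation at the critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a zero mode of the massless Dirac operator $\alpha\cdot D+Q$ on $\mathbb R^3$, with $Q\in L^3$, decays at an integer rate $k\le C\|Q\|_{L^3}^6$. This is sharp up to the constant for every $k$. For Schrödinger operators on $\mathbb R^n$, $n\ge3$, we prove the bound $C_\varepsilon(1+\int|V|^{n/2})^{1+\varepsilon}$, which is sharp up to $\varepsilon$. The same bounds hold for the order of vanishing of normalized local solutions. This gives a quantitative form of the Jerison–Kenig theorem and of its three-dimensional Dirac analogue.

## 1. Introduction

Let $H=\alpha\cdot D+Q(x)$ on $\mathbb R^3$, where $D=-i\nabla$. Saitō and Umeda [SU] proved that if $|Q|\le C\langle x\rangle^{-\rho}$ with $\rho>1$, then every zero mode is $O(|x|^{-2})$. They excluded zero resonances for $\rho>3/2$, and Aiba [A] did so for $\rho>1$. The rate $|x|^{-2}$ is attained by the Loss–Yau example [LY]. How large a magnetic field must be to have any zero mode was studied by Frank and Loss [FL] and settled by Wang and Zhang [WZ].

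We determine how large $Q$ must be to have a zero mode with a prescribed rate of decay. The natural measure of size is $\|Q\|_{L^3}$, which is invariant under dilations and inversions. After an inversion, the problem is to bound the order of vanishing of a solution by the scale-invariant norm of the potential.

### Previous results

*Qualitative results.* Jerison and Kenig [JK] proved strong unique continuation for $|\Delta u|\le V|u|$ with $V\in L^{n/2}$. For the Dirac operator the corresponding Carleman inequality fails at the critical exponent. In $\mathbb R^3$ that method reaches potentials in $L^{7/2}$ (Jerison [J], Kim [K]).

For Dirac operators with $L^n$ potentials, unique continuation from open sets follows from Wolff [W2]; see Mandache [Ma]. For $|\Delta u|\le W|\nabla u|$ with $W\in L^n$, Wolff proved strong unique continuation for $n=3,4$ [W1] and disproved it for $n\ge5$ [W3]. See also Koch–Tataru [KT], and the preprint [ELS] for a qualitative statement on Dirac–Coulomb operators.

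*Quantitative results.* For bounded $V$, normalized solutions vanish to order at most $C(1+\|V\|_\infty^{2/3})$ [BK]. For $V\in L^t$ with $n/2<t\le n$, Davey [D] obtained the exponent
$$\frac{4nt}{(2t-n)(3n+2)}+\varepsilon$$
in place of $2/3$. For first-order terms in $L^t$, $t>n$, Caro, Ervedoza and Thabouti [CET] proved three-ball inequalities with the exponent $2t/(t-n)$. Both exponents blow up at the critical value of $t$. The recent papers [MZ, LT] also assume $t>n/2$. Malinnikova and Vessella [MV] treat critical classes, but without explicit dependence on the norms. To my knowledge, no bound by a power of the critical norm was known for either operator.

### New results

Write $[u]_R=\big(R^{-n}\int_{R<|x|<2R}|u|^2\big)^{1/2}$.

**Theorem 1.** *Let $Q\in L^3(\mathbb R^3)$ be matrix-valued, not necessarily Hermitian. Let $0\ne f\in H^1_{loc}$ satisfy $Hf=0$ and $\langle x\rangle^{-s}f\in L^2$ for some $s<3/2$. Then $f\in H^1$, and $[f]_R=R^{-k+o(1)}$ as $R\to\infty$ for an integer $k$ with*
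$$2\le k\le C\|Q\|_{L^3}^6 .$$
*Conversely, for every integer $k\ge2$ there is a Hermitian $4\times4$ potential $Q\in C_c^\infty$ with $\|Q\|_{L^3}^6\le Ck$ that has a zero mode with $|f|\asymp|x|^{-k}$ at infinity.*

**Theorem 2.** *Let $n\ge3$ and $0\le V\in L^{n/2}(\mathbb R^n)$. Let $0\neq u\in H^1_{loc}$ satisfy $|\Delta u|\le V|u|$ and $\langle x\rangle^{-s}u\in L^2$ for some $s<n/2$. Then $[u]_R=R^{-k+o(1)}$ for an integer $k$ with*
$$k\le C_{n,\varepsilon}\Big(1+\int V^{n/2}\Big)^{1+\varepsilon}\qquad\text{for every }\varepsilon>0.$$
*For every integer $m\ge1$ there is an example with $k\ge m$ and $\int V^{n/2}\le Cm$.*

I do not know whether $\varepsilon$ can be removed. We treat the two equations together, in the following settings.

- **(D)** $n=3$, $\ |\alpha\cdot\nabla u|\le W|u|$, $\ d\mu=W^3dx$, and $\kappa=1$. The $\alpha_j$ are any anticommuting Hermitian matrices with $\alpha_j^2=1$.
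- **(S)** $n\ge3$, $\ |\Delta u|\le V|u|$, $\ d\mu=V^{n/2}dx$, and $\kappa\in(0,1]$ is arbitrary but fixed.

A *solution* is a function in $H^1_{loc}$ satisfying the inequality, with $\mu$ locally finite.

**Theorem 3.** *In either setting, let $u$ be a solution in $B_1$ with $M=\mu(B_1)<\infty$ and $\|u\|_{L^2(B_1)}\le1$. Suppose that $|u|\ge e^{-N}$ on a set $E\subset B_{1/2}$ with $|E|\ge\theta|B_{1/2}|$, where $N\ge0$ and $0<\theta\le\frac12$. Then*
$$\|u\|_{L^2(B_r)}\ge r^{Ck}\quad(0<r\le\theta),\qquad k=N+\big((1+M)\log(1/\theta)\big)^{1+\kappa}.$$

We normalize by a level set because solutions with a given critical norm can concentrate on arbitrarily small balls. Theorem 3 has two immediate consequences.

1. *Strong unique continuation holds for (D) with $W\in L^3_{loc}$.* If $u$ vanishes to infinite order at $x_0$, then $u=0$ on $B(x_0,\rho/2)$ whenever $\overline B(x_0,\rho)$ lies in the domain. So the set of such points is open and closed.
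2. *For every $t>n/2$, the exponent in the subcritical problem is at most $n/2+\varepsilon$.* Suppose $\|V\|_{L^t(B_1)}\le A$ with $A\ge2$, that $|u|\le C$, and that $\sup_{B_{1/4}}|u|\ge1$. Hölder estimates give $|u|\ge\frac12$ on a ball of radius $A^{-C}$. Hence the order of vanishing at $0$ is at most $C_{t,\varepsilon}A^{n/2+\varepsilon}$.

### Method

The Hessian of $\log|x-a|$ has nonnegative trace on every 2-plane. Sums of such functions are therefore pseudoconvex weights, and they can have wells wherever $\mu$ concentrates. In case (D) our weight is a discrete version of
$$\iint\log\big(|x-a|^{1/4}+|a-b|^{1/4}\big)\,d\mu(a)\,d\mu(b),$$
which grows like a multiple of $\mu(\mathbb R^3)^2\log|x|$. Near each point this weight is either strongly pseudoconvex or almost radial on a long annulus. This yields a maximum principle for weighted local $L^2$ norms of $u$.

Several ideas come from earlier work. Weights adapted to the potential appear in [KT], and the gain in Carleman inequalities on thin sets is due to Wolff [W1, W2]. Weights with many logarithmic poles were used in the plane in [DF]. Our comparison weights are limiting Carleman weights [DKSU].

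**Conventions.** Constants depend only on $n$, $\kappa$ and the number of components of $u$, unless indicated. Put $\gamma=\kappa/(1+\kappa)$, $q=2n/(n-2)$ and $q'=2n/(n+2)$. Both settings are invariant under translations, dilations and the Kelvin transform
$$u^*(x)=|x|^{-3}(\alpha\cdot x)\,u(x/|x|^2)\ \text{ in (D)},\qquad u^*(x)=|x|^{2-n}u(x/|x|^2)\ \text{ in (S)}.$$
In each case $\mu$ is replaced by its push-forward.

## 2. Estimates for logarithmic weights

Identify $\mathbb R^n\setminus0$ with $Z=\mathbb R\times S^{n-1}$ by $x=e^s\omega$. Norms and derivatives on $Z$ refer to the product metric.

In (D), let $\mathcal A=-\sum_{j<k}\alpha_j\alpha_k(x_j\partial_k-x_k\partial_j)$. This operator is self-adjoint on $S^2$, and
$$(\alpha\cdot x)(\alpha\cdot\nabla)=\partial_s-\mathcal A,\qquad \mathcal A(\mathcal A+1)=-\Delta_{S^2}.$$
Its spectrum is $\mathbb Z\setminus\{-1\}$. Eigenfunctions with eigenvalue $j$ are spherical harmonics of degree $j$ or $-j-1$. Put $\Sigma=\mathbb Z\setminus\{1\}$.

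In (S), let $\mathcal A$ be multiplication by $j$ on spherical harmonics of degree $j$, and put $\Sigma=\mathbb Z$. Then
$$\mathcal P_\tau:=e^{\tau s}|x|^2\Delta e^{-\tau s}=(\partial_s-\tau-\mathcal A)(\partial_s-\tau+\mathcal A+n-2).$$

We use two published results.

- **Sogge [So].** A spherical harmonic $Y$ of degree $j$ on $S^{n-1}$ satisfies $\|Y\|_q\le C(1+j)^{1/q}\|Y\|_2$.
- **Jerison–Kenig [JK].** For $\tau\notin\mathbb Z$ and $w\in C_c^\infty(Z)$, we have $\|w\|_q\le C\|\mathcal P_\tau w\|_{q'}$, where $C$ depends only on $n$ and a lower bound for $\operatorname{dist}(\tau,\mathbb Z)$.

**Lemma 4.** *For $\lambda\ge1$, $\tau\in\mathbb R$ and $w\in H^1(Z)$,*
$$\|w\|_q\le C(1+|\tau|/\lambda)^{1/q}\big(\|\partial_sw\|_2+\|(\mathcal A+\tau)w\|_2+\lambda\|w\|_2\big).$$

*Proof.* Decompose $w=\sum w_j$ along the eigenspaces of $\mathcal A$. Put $\lambda_j=\lambda+|j+\tau|$ and $e_j=\|\partial_sw_j\|_2+\lambda_j\|w_j\|_2$. The part with $|j|>2|\tau|$ has $H^1$ norm at most $C(\sum e_j^2)^{1/2}$, so Sobolev's inequality handles it.

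For the remaining $j$, interpolate between $\|w_j\|_2\le\lambda_j^{-1}e_j$ and $\|w_j\|_{L^\infty_sL^2_\omega}\le\lambda_j^{-1/2}e_j$. Sogge's bound then gives
$$\|w_j\|_q\le C(1+|\tau|)^{1/q}\lambda_j^{-1/2-1/q}e_j.$$
Sum by Cauchy–Schwarz, using $\sum_j\lambda_j^{-1-2/q}\le C\lambda^{-2/q}$. ∎

**Lemma 5.** *Let $\lambda,C_0\ge1$, and let $\chi\in C_c^\infty(Z)$ satisfy $|\nabla^j\chi|\le C_0\lambda^j$ for $j\le2$. Let $\Gamma$ be the $(C_0\lambda)^{-1}$-neighbourhood of $\operatorname{supp}\nabla\chi$, and let $u$ be a solution in $\Omega\supset\Gamma\cup\operatorname{supp}\chi$. Assume one of the following:*

*(a) $\chi$ is supported in a slab $|s-s_0|\le C_0/\lambda$;*

*(b) $\lambda=1$ and $\operatorname{dist}(\tau,\Sigma)\ge1/C_0$.*

*If $\mu(\Omega)(1+|\tau|/\lambda)^\gamma\le\varepsilon_0$, then $v=e^{\tau s}u$ satisfies $\|\chi v\|_2\le C\|v\|_{L^2(\Gamma)}$. Here $\varepsilon_0>0$ and $C$ depend on $C_0$.*

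*Proof in case (D).* Let $w=\chi v$ and $f=(\partial_s-\tau-\mathcal A)w$. Then
$$\|f\|_2^2=\|\partial_sw\|_2^2+\|(\mathcal A+\tau)w\|_2^2\ge c\lambda^2\|w\|_2^2,$$
by Poincaré's inequality in (a) and the spectral gap in (b). Also $|f|\le e^sW|w|+C\lambda|v|1_\Gamma$. By Lemma 4,
$$\|e^sWw\|_2\le\mu(\Omega)^{1/3}\|w\|_6\le C\varepsilon_0^{1/3}\|f\|_2.$$
Absorbing this term gives $\|f\|_2\le C\lambda\|v\|_{L^2(\Gamma)}$, and the claim follows.

*Proof in case (S).* We use only $\mu(\Omega)\le\varepsilon_0$. In (a), changing $\tau$ by $O(\lambda)$ affects only the constant, so we may assume $|\tau|\ge\lambda$ and $\tau\in\mathbb Z+\frac12$. Put $T=1+|\tau|\ge\lambda$. Let $Z_0$ be the slab in (a), and $Z_0=Z$ in (b).

On harmonics of degree $j$ we have $\mathcal P_\tau=(\partial_s-b_1)(\partial_s-b_2)$, with $b_1=\tau+j$ and $b_2=\tau-j-n+2$. These satisfy
$$\max|b_i|\ge cT,\qquad \min|b_i|\ge c\big(1+\big|j-|\tau|\big|\big).$$
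So on each degree, $\mathcal P_\tau^{-1}$ is convolution in $s$ with a kernel whose $L^1$ and $L^\infty$ norms are at most $C/T$. For $f$ supported in $Z_0$, the function $g=\mathcal P_\tau^{-1}f$ therefore has $L^2$ norm at most $C(\lambda T)^{-1}\|f\|_2$ on the double of $Z_0$. By Plancherel,
$$\|\partial_sg\|_2+\|(\mathcal A-|\tau|)g\|_2\le CT^{-1}\|f\|_2.$$
Lemma 4, applied after a cutoff in $s$, gives
$$\|g\|_{L^q(Z_0)}\le C(T/\lambda)^{1/q}T^{-1}\|f\|_2\le C(\lambda T)^{-1/2}\|f\|_2.$$

The adjoint of $\mathcal P_\tau^{-1}$ is its conjugate by $s\mapsto-s$. Hence the same bound holds from $L^{q'}(Z_0)$ to $L^2(Z_0)$. By [JK], $\mathcal P_\tau^{-1}$ is bounded from $L^{q'}$ to $L^q$. For $w=\chi v\in W^{2,q'}$ we conclude that
$$\|w\|_q+(\lambda T)^{1/2}\|w\|_2\le C\|\chi\mathcal P_\tau v\|_{q'}+C(\lambda T)^{-1/2}\|[\mathcal P_\tau,\chi]v\|_2 .$$

The first term on the right is at most $C\mu(\Omega)^{2/n}\|w\|_q$ and is absorbed. For the second, pair $\mathcal P_\tau v$ with $\zeta^2v$, where $\zeta$ is supported in $\Gamma$, equals $1$ near $\operatorname{supp}\nabla\chi$, and has $|\nabla\zeta|\le C\lambda$. Absorbing the potential by Sobolev's inequality gives $\|\nabla(\zeta v)\|_2\le CT\|v\|_{L^2(\Gamma)}$. Thus $\|[\mathcal P_\tau,\chi]v\|_2\le C\lambda T\|v\|_{L^2(\Gamma)}$, which finishes the proof. ∎

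Define
$$h(\xi,z)=\tfrac12\log\big(1-2\xi\cdot z+|\xi|^2|z|^2\big).$$
For $\xi\ne0$ this equals $\log\big|z-\xi/|\xi|^2\big|+\log|\xi|$.

**Corollary 6.**

**(A)** *Let $u$ be a solution in $\Omega=\{r_1/2<|x-a|<2r_2\}$, and let $\Omega'=\{r_1<|x-a|<r_2\}$. If $\operatorname{dist}(\tau,\Sigma)\ge\delta$ and $\mu(\Omega)(1+|\tau|)^\gamma\le\varepsilon_\delta$, then*
$$\int_{\Omega'}|x-a|^{2\tau-n}|u|^2dx\le C_\delta\int_{\Omega\setminus\Omega'}|x-a|^{2\tau-n}|u|^2dx.$$

**(B)** *Let $\ell(x)=\tau\big(h(\xi,x-y)-h(\eta,x-y)\big)$, where $\xi\ne\eta$ and $|\xi|,|\eta|\le1/(100r)$. If $u$ is a solution in $B(y,2r)$ and $\mu(B(y,2r))(1+r|\nabla\ell(y)|)^\gamma\le\varepsilon_1$, then*
$$\|e^\ell u\|_{L^2(B(y,r))}\le C\|e^\ell u\|_{L^2(B(y,2r)\setminus B(y,r))}.$$

*Proof.* Part (A) is Lemma 5(b). For (B), scale to $y=0$ and $r=1$. Put $\lambda=1/|\xi-\eta|\ge50$, so that $|\tau|/\lambda=|\nabla\ell(0)|$.

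If $\eta=0$, then $\ell=\tau\log|x-a|+\text{const}$ with $|a|=\lambda$. Apply Lemma 5(a) in polar coordinates about $a$, with a cutoff equal to $1$ on $B_{4/3}$ and supported in $B_{5/3}$.

If $\eta\neq0$, let $b=\eta/|\eta|^2$ and $\iota(x)=b+|b|^2(x-b)/|x-b|^2$. This inversion fixes $0$. On $B_2$ it is close to an isometry and has bounded derivatives. Moreover $\ell=\tau\log|\iota(x)-a|+\text{const}$, where $a=\iota(\xi/|\xi|^2)$, with $a=b$ if $\xi=0$. Again $|a|=\lambda$. Apply the same argument to the corresponding Kelvin transform of $u$. ∎

## 3. Strongly pseudoconvex weights

**Lemma 7.** *Given $C_1\ge1$ and $\delta>0$, there is $G_0$ with the following property. Let $G\ge G_0$, and let $\phi\in C^3(B_2)$ satisfy:*

*(i) the trace of $\nabla^2\phi$ on every 2-plane is at least $G$;*

*(ii) $\phi=\tau\log|x-a|+\psi$, where $\tau\ge0$, $R=|a|\ge4$, $|\nabla^2\psi|+|\nabla^3\psi|\le C_1G$, and either $\tau=0$ or $|\nabla\psi|\le C_1GR$.*

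*If $u\in L^2(B_2)$ is a solution and $\mu(B_2)(1+G+\sup|\nabla\phi|)^\gamma\le\varepsilon_1$, then*
$$\|e^\phi u\|_{L^2(B_1)}\le\delta\|e^\phi u\|_{L^2(B_2)}.$$

*Proof.* Constants may depend on $C_1$, and $o(1)$ refers to $G\to\infty$. We distinguish two cases.

- Case I: $\tau\le4(C_1+1)GR^2$. Then $|\nabla^2\phi|+|\nabla^3\phi|\le CG$.
- Case II: $\tau>4(C_1+1)GR^2$.

*Step 1: a maximum point where the gradient is large.* Suppose that $\|e^\phi u\|_{L^2(B_2)}=1$ and the conclusion fails. Put $\rho=G^{-1/2}$. Some $x_1\in B_1$ has $\|e^\phi u\|_{L^2(B(x_1,\rho))}\ge c\delta\rho^{n/2}$.

Let $e$ be a unit eigenvector of $\nabla^2\phi(x_1)$ for its largest eigenvalue $\lambda\ge G/2$, with sign chosen so that $\partial_e\phi(x_1)\ge0$. For a small constant $t\le1/10$, put
$$\Theta(x)=\tfrac G8\big(t^2-|x-x_1-te|^2\big),\qquad\tilde\phi=\phi+\Theta .$$
Then $|\nabla\Theta|\le G$ and $\Theta(x_1)=0$. The trace of $\nabla^2\tilde\phi$ on 2-planes is at least $G/2$.

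Let $y$ maximize $I(y)=\|e^{\tilde\phi}u\|_{L^2(B(y,\rho))}$ over $|y|\le3/2$. We have
$$c\delta\rho^{n/2}e^{-\sqrt G}\le I(x_1)\le I(y)\le e^{\Theta(y)+\sqrt G}.$$
Hence $|y-x_1-te|\le t+o(1)$. In particular $|y|\le5/4$, $|y-x_1|\le3t$ and $(y-x_1)\cdot e\ge-o(1)$.

Let $p=\nabla\tilde\phi(y)$. In Case I,
$$p\cdot e\ge(\lambda-G/4)(y-x_1)\cdot e+Gt/4-CGt^2.$$
Fixing $t$ small gives $|p|\ge cG$. In Case II,
$$|p|\ge \frac{2\tau}{3R}-(C_1+1)GR\ge\frac{\tau}{3R}.$$

*Step 2: a supporting weight.* Expand
$$h(\xi,z)=-\xi\cdot z+\tfrac12|\xi|^2|z|^2-(\xi\cdot z)^2+h_3(\xi,z).$$
Here $|\nabla_\xi h_3|\le C|\xi|^2|z|^3$ for $|\xi||z|\le\frac12$. For $b\in\mathbb R^n$ and $\tau'>0$, set
$$\xi=\tfrac12(b-p/\tau'),\qquad\eta=\tfrac12(b+p/\tau'),\qquad\ell(y+z)=\tau'\big(h(\xi,z)-h(\eta,z)\big).$$
Then $\nabla\ell(y)=p$ and
$$\nabla^2\ell(y)=\mathcal H(p,b):=p\otimes b+b\otimes p-(p\cdot b)\,\mathrm{Id}.$$
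This matrix has trace zero on each 2-plane containing $p$. It maps $\hat p=p/|p|$ to $|p|b$.

Put $b_0=0$ in Case I, and $b_0=(a-y)/|a-y|^2$ in Case II. Then $X_0=\nabla^2\tilde\phi(y)-\mathcal H(p,b_0)$ is $O(G)$. In Case II this holds because $\tau\log|x-a|$ has Hessian $\mathcal H(-\tau b_0,b_0)$ at $y$, while $|p+\tau b_0|\le CGR$ and $|b_0|\le2/R$.

Choose $b=b_0+b_1$, where $b_1=|p|^{-1}(X_0-G/4)\hat p$. The matrix $X=\nabla^2\tilde\phi(y)-\mathcal H(p,b)$ is $O(G)$ and satisfies $X\hat p=\frac G4\hat p$. Its trace on each 2-plane containing $p$ is at least $G/2$. Therefore $G/4\le X\le CG$.

We now choose $\tau'$ so that $|\xi|,|\eta|\le C$ and
$$\tilde\phi(y+z)-\tilde\phi(y)-\ell(y+z)=\tfrac12Xz\cdot z+O(G|z|^3)\qquad(|z|\le c).\tag{1}$$

In Case I, take $\tau'$ so large that $|\xi|+|\eta|\le CG/|p|\le C$. Then
$$\tau'|h_3(\xi,z)-h_3(\eta,z)|\le C|p|(G/|p|)^2|z|^3\le CG|z|^3.$$

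In Case II, take $\tau'=\tau$. Then $|\xi-b_0|+|\eta|\le CGR/\tau\le C/R$, so
$$\tau|h_3(\xi,z)-h_3(b_0,z)|+\tau|h_3(\eta,z)|\le CGR\cdot R^{-2}|z|^3.$$
This proves (1) in both cases.

*Step 3: contradiction.* Fix a large number $L$. For $G$ large, Corollary 6(B) applies with $r=L\rho$. The right side of (1) is at most $C$ for $|z|\le\rho$, and at least $L^2/8-1$ for $L\rho\le|z|\le2L\rho$. This annulus is covered by $CL^n$ balls of radius $\rho$ centred in $B_{3/2}$. By maximality of $I(y)$,
$$I(y)\le CL^{n/2}e^{-L^2/8}I(y).$$
Since $I(y)>0$, this is false for large $L$. ∎

## 4. The weight and the maximum principle

In this section $\mu$ is a finite absolutely continuous measure on $\mathbb R^n$ of mass $M$, and $\beta=\frac14$. Two large parameters $K$ and $\Lambda$ will be fixed in Proposition 10. Until then, constants do not depend on them.

### 4.1. Atoms

An *atom* is a point $A_i=(a_i,t_i)\in\mathbb R^n\times(0,\infty)$ together with a mass $m_i>0$. Identify $\mathbb R^n$ with $\mathbb R^n\times\{0\}$. For a finite family of atoms put
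$$r_i(x)=|x-A_i|,\qquad d(x)=\min_ir_i(x),$$
$$P(x,r)=\sum_jm_j\big(1+r_j(x)/r\big)^{-\beta},\qquad F(x)=P(x,d(x)).$$
The function $P$ increases in $r$, while $r^{-\beta}P$ decreases. It changes by a bounded factor when $x$ moves by $O(r)$.

**Lemma 8.** *Suppose a nonempty finite family of atoms, each of mass at least $1$, is prescribed. Let $\bar M$ be their total mass plus $\Lambda M$. One can add at most $\Lambda M\bar M^\kappa$ atoms, of total mass at most $\Lambda M$, so that the enlarged family satisfies*
$$m_iP(a_i,t_i)^\kappa\ge c\quad\text{for all }i,\tag{2}$$
$$\mu\big(B(x,d(x)/2)\big)F(x)^\kappa\le C/\Lambda\quad\text{for all }x.\tag{3}$$

*Proof.* Define $\tilde P$ like $P$, but using the measure $\Lambda\mu$ together with the prescribed atoms. For a dyadic cube $I$ with centre $c_I$ and side $l_I$, put $\tilde P_I=\tilde P(c_I,l_I)\le\bar M$.

Start from a generation so fine that all its cubes have $\Lambda\mu(I)<\bar M^{-\kappa}$, and proceed to coarser generations. Let $m_I$ be the $\Lambda\mu$-measure of the part of $I$ not covered by previously selected cubes. If $m_I\tilde P_I^\kappa\ge1$, select $I$ and add the atom $(c_I,l_I)$ with mass $m_I$.

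The bounds on the number and total mass are immediate. Every dyadic cube satisfies
$$\Lambda\mu(I)\le\sum_{I'\subset I\text{ selected}}m_{I'}+\tilde P_I^{-\kappa}.\tag{4}$$

We have $P\le C\tilde P$, because $|x-y|\le C|x-(c_I,l_I)|$ for $y\in I$. Conversely, cover each ball $B(x,2^jr)$, $j\ge0$, by boundedly many dyadic cubes of comparable size. Apply (4) to them and sum with weights $2^{-j\beta}$. This gives
$$\tilde P(x,r)\le CP(x,r)+C\tilde P(x,r)^{-\kappa}.$$
For a selected cube, $\tilde P_I^{-\kappa}\le m_I\le 2P(c_I,l_I)$. Hence $\tilde P_I\le CP(c_I,l_I)$, which proves (2). For prescribed atoms (2) is trivial.

Finally, cover $B(x,d(x)/2)$ by boundedly many dyadic cubes of side between $d(x)/(20n)$ and $d(x)/(10n)$ that meet it. By the definition of $d(x)$, none of them contains a selected cube. Now (4) and $P\le C\tilde P$ give (3). ∎

### 4.2. The main part of the weight

Fix the family given by Lemma 8, and let $J$ be its cardinality. Put $d_{ij}=|a_i-a_j|+t_i+t_j$. These numbers satisfy the triangle inequality. Define
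$$p_i(r)=\sum_j\frac{m_jr^\beta}{r^\beta+d_{ij}^\beta},\qquad s_i(r)=m_ip_i(r)^\kappa,\qquad g_i(r)=\int_1^rs_i(\varrho)\frac{d\varrho}\varrho,$$
$$\phi(x)=\sum_ig_i(r_i(x)).$$
A dot denotes $r\partial_r$. Differentiation gives $0\le\dot p_i\le\beta p_i$ and $|\ddot p_i|\le\beta\dot p_i$. It also gives
$$0\le\dot s_i\le s_i,\qquad|\ddot s_i|\le\dot s_i,\qquad\dot s_i\asymp m_ip_i^{\kappa-1}\sum_jm_j\min\Big(\frac r{d_{ij}},\frac{d_{ij}}r\Big)^\beta.\tag{5}$$
In particular, $s_i$ and $\dot s_i$ change by bounded factors when $r$ does.

From now on, $p_i$, $s_i$ and their derivatives are evaluated at $r_i$ unless an argument is shown. Since $r_i+d_{ij}\asymp r_i+r_j$, and by (2),
$$p_i\asymp P(x,r_i),\qquad s_i\ge c.\tag{6}$$

With $z=x-a_i$, the Hessian of $g_i(r_i)$ is $s_ir_i^{-2}\,\mathrm{Id}-(2s_i-\dot s_i)r_i^{-4}z\otimes z$. Since $|z|\le r_i$, the trace of $\nabla^2\phi(x)$ on every 2-plane is at least
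$$G(x):=\sum_i\dot s_i/r_i^2 .$$

The functions $G$ and $F$ vary by bounded factors on $B(x,d(x)/2)$. From (6) we have $s_i\le Cm_iF^\kappa(r_i/d)^\beta$, and therefore
$$1+d|\nabla\phi|+d^2G\le C\sum_is_i\frac d{r_i}\le CF^{1+\kappa}.\tag{7}$$

For each nonempty set $S$ of indices, fix $j_S\in S$ minimizing $\sum_{i\in S}m_id_{ij}^\beta$ over $j\in S$, and put $a_S=a_{j_S}$. Call an index $i$ *flat at $x_0$* if $\dot p_i\le\varepsilon_*p_i$ at $r_i(x_0)$. The small constant $\varepsilon_*$ is fixed in the next proof.

**Lemma 9.** *Suppose some index is flat at $x_0$, and let $R$ be the least value of $r_i(x_0)$ over flat indices. There is a nonempty set $S$ such that $r_i$ and $|x_0-a_i|$ lie in $[0.95R,1.05R]$ for $i\in S$, $d_{ij}\le R/10$ for $i,j\in S$, and, at $x_0$,*
$$\sum_{i\in S}s_i\Big(\frac{d_{ij_S}}R\Big)^{1/4}+\sum_{j\notin S,\ r_j\ge R}s_j\Big(\frac R{r_j}\Big)^{1/2}\le CGR^2.\tag{8}$$

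*Proof.* Let $i_0$ be flat with $r_{i_0}=R$. Put
$$S=\{j:d_{i_0j}<R/20\},\qquad S'=\{j:d_{i_0j}<R/40\}.$$
The indices outside $S'$ contribute at most $C\dot p_{i_0}$ to $p_{i_0}$. Fix $\varepsilon_*$ so that this is at most $p_{i_0}/2$. Then the total masses of $S'$ and $S$ are both comparable to $m:=P(x_0,R)$. For $i\in S$ we get $p_i\asymp m$ and $s_i\asymp m_im^\kappa$. The stated bounds on distances follow from the definition of $S$.

If $i\in S'$, $j\notin S$ and $r_j\ge R$, then $R/40\le d_{ij}\le5r_j$. So (5) yields
$$CGR^2\ge m^{\kappa-1}\sum_{i,j\in S}m_im_j(d_{ij}/R)^\beta+m^\kappa\sum_{j\notin S,\ r_j\ge R}m_j(R/r_j)^\beta .$$
The first term controls the first sum in (8), by the choice of $j_S$. The second term controls the second sum, because $s_j\le Cm_jm^\kappa(r_j/R)^\beta$ when $r_j\ge R$. ∎

In the situation of Lemma 9, put $\tau=\sum_{i\in S}s_i$. Here and in (9), $s_i$, $d$ and $G$ are evaluated at $x_0$. We claim that on $B(x_0,d/10)$,
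$$\phi=\tau\log|x-a_S|+\psi,\qquad|\nabla\psi|\le CGR,\quad|\nabla^2\psi|\le CG,\quad|\nabla^3\psi|\le CG/d.\tag{9}$$
To see this, note that $|\nabla^lg_j(r_j)|\le Cs_jr_j^{-l}$ for $l=1,2,3$. There are three kinds of terms.

- If $j\notin S$ and $r_j\ge R$, use (8).
- If $j\notin S$ and $r_j<R$, then $j$ is not flat. So $s_j\le C\dot s_j$, and we use the definition of $G$.
- If $i\in S$, the gradient of $g_i(r_i(x))-s_i\log|x-a_S|$ is
$$\big(s_i(r_i(x))-s_i\big)\nabla\log r_i+s_i\nabla\log\frac{r_i}{|x-a_S|}.$$
By (5) and $|A_i-a_S|\le d_{ij_S}$, its derivatives of order $l-1$ are at most $CR^{-l}(\dot s_i+s_id_{ij_S}/R)$. By (8), these bounds sum to at most $CGR^{2-l}$.

If no index is flat, the second argument applies to every term. The last two bounds in (9) then hold with $\tau=0$.

### 4.3. Correcting the slope on annuli

We next move the radial slope of the weight away from $\Sigma$. For each nonempty $S$ put
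$$r_S^-=100\max_{i\in S}|A_i-a_S|,\qquad r_S^+=\tfrac1{100}\min_{j\notin S}|A_j-a_S|,$$
with $\min\emptyset=\infty$. Let $N_S=\{r_S^-<|x-a_S|<r_S^+\}$.

On $N_S$ we have $0.99\le d(x)/|x-a_S|\le1.01$ and $S=\{i:r_i(x)<2d(x)\}$. Hence the sets $N_S$ are disjoint.

If $N_S\ne\emptyset$, every distance between atoms of $S$ is smaller than every distance from an atom of $S$ to an atom outside $S$. Any two such sets $S$ are therefore nested or disjoint, so there are at most $2J$ of them.

Let $\tau_S(r)$ be the least element of $\mathbb Z+\frac14$ that is at least $K\sum_{i\in S}s_i(r)$. It is nondecreasing in $r$. Define
$$\Psi_S(r)=\int_0^r1_{\{r_S^-<\varrho<r_S^+\}}\Big(\tau_S(\varrho)-K\sum_{i\in S}s_i(\varrho)\Big)\frac{d\varrho}\varrho,$$
$$\Psi(x)=\sum_S\Psi_S(|x-a_S|),\qquad\Phi=K\phi+\Psi .$$
By disjointness, $|\nabla\Psi|\le2/d$ almost everywhere. Also, on $N_S$ every term of $\Psi$ other than the one indexed by $S$ is constant.

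### 4.4. The maximum principle

For $u\in L^2_{loc}(\mathbb R^n)$ put
$$U(x)=\|e^\Phi u\|_{L^2(B(x,d(x)/20))}.$$
This function is bounded on bounded sets.

**Proposition 10.** *The parameters $K$ and $\Lambda$ can be chosen independently of $\mu$ and the prescribed atoms so that the following holds. Each $x_0$ has a bounded open neighbourhood $\Omega(x_0)$ such that:*

*(a) for each atom, either $\Omega(x_0)\subset B(x_0,r_i(x_0)/10)$, or $r_i\ge10t_i$ throughout $\Omega(x_0)$;*

*(b) if $u$ is a solution in $\Omega(x_0)$, then $U(x_0)\le\frac12\sup_{\Omega(x_0)}U$.*

*Proof.* We choose, in order, a threshold $G_1$, an integer $l$, then $K$, then $\Lambda$. Write $d=d(x_0)$ and $w=G(x_0)d^2$.

**Case $Kw\ge G_1$.** Take $\Omega(x_0)=B(x_0,d/10)$, so that (a) holds. Rescale this ball to $B_2$. By (9), $K\phi$ satisfies (i) and (ii) of Lemma 7 with parameter $cKw$, and with $C_1$ independent of all our choices.

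By (3) and (7), the quantity that must be small in Lemma 7 is at most
$$C\Lambda^{-1}F^{-\kappa}(KF^{1+\kappa})^\gamma=CK^\gamma/\Lambda .$$
This is at most $\varepsilon_1$ once $\Lambda$ is large.

The oscillation of $\Psi$ on the ball is bounded. The ball is covered by boundedly many balls $B(x,d(x)/20)$ centred in it. So Lemma 7 gives $U(x_0)\le C\delta\sup_{\Omega(x_0)}U$. Fix $\delta=1/(2C)$. This determines $G_1$.

**Case $Kw<G_1$.** For $K$ large, $w$ is as small as we wish. A nearest atom has $\dot s_i\le w$ and $s_i\ge c$, so it is flat. Thus Lemma 9 applies with $R=d$. From (8) and (6),
$$d_{ij_S}\le Cw^4d\quad(i\in S),\qquad r_j\ge cw^{-2}d\quad(j\notin S).$$
Inserting these bounds into (8) gives
$$\sum_{i\in S}s_i\frac{d_{ij_S}}d+\sum_{j\notin S}s_j\frac d{r_j}\le Cw^2.\tag{10}$$

Put $a=a_S$ and $r_0=|x_0-a|\asymp d$. Define
$$\Omega_j=\{2^{-j}r_0<|x-a|<2^jr_0\},\qquad\Omega(x_0)=\Omega_{l+1}.$$
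For $K$ large in terms of $l$ and $G_1$, we have $\Omega(x_0)\subset N_S$. Also (a) holds: atoms outside $S$ satisfy the first alternative, and atoms in $S$ satisfy the second.

On $\Omega(x_0)$, replace $r_i(x)$ by $|x-a|$ for $i\in S$, and by $r_i(x_0)$ for $i\notin S$. By (10), this changes $K\phi$ by at most $C_lKw^2\le C_lG_1^2/K$. Fix $K$ so that this is at most $1$. By the definition of $\Psi$,
$$\Big|\Phi(x)-\Phi(x_0)-\int_{r_0}^{|x-a|}\tau_S(r)\frac{dr}r\Big|\le2\qquad\text{on }\Omega(x_0).$$

Put $\tau=\tau_S(r_0)$ and $\ell(x)=\Phi(x_0)+\tau\log(|x-a|/r_0)$. Since $\tau_S$ is nondecreasing and $K\sum_{i\in S}\dot s_i\le CG_1$,
$$\ell\le\Phi+2\ \text{ on }\Omega(x_0),\qquad\Phi\le\ell+C(1+G_1)\ \text{ on }\Omega_1.$$

The set $\Omega(x_0)$ is covered by $Cl$ balls $B(x,d(x)/20)$ centred in it, and $F\ge c_lF(x_0)$ on it. By (7), $0<\tau\le CKF(x_0)^{1+\kappa}$. So (3) gives
$$\mu(\Omega(x_0))(1+\tau+n)^\gamma\le C_lK^\gamma/\Lambda.$$
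For large $\Lambda$, Corollary 6(A) therefore applies with exponent $\tau+n/2$, whose distance from $\mathbb Z$ is $\frac14$.

With $Y_j=\int_{\Omega_j}e^{2\ell}|u|^2$, it gives $Y_j\le C(Y_{j+1}-Y_j)$ for $1\le j\le l$. Consequently
$$U(x_0)^2\le e^{C(1+G_1)}Y_1\le e^{C(1+G_1)}(1+1/C)^{-l}\,Cl\sup_{\Omega(x_0)}U^2 .$$
The constants here do not depend on $l$, $K$ or $\Lambda$. Choosing $l$ large in terms of $G_1$ proves (b). ∎

From now on $K$ and $\Lambda$ are fixed and are absorbed into the constants.

## 5. Proof of the upper bounds

### Theorems 1 and 2

Let $u\neq0$ be a solution on $\mathbb R^n$ with $M=\mu(\mathbb R^n)<\infty$ and $\langle x\rangle^{-s}u\in L^2$, where $s<n/2$.

Fix $\tau\notin\Sigma$ and put $c_j=4^{\tau j}[u]_{2^j}^2$. Since $\mu$ is small near infinity, Corollary 6(A) gives
$$\sum_{j_1<j<j_2}c_j\le C_\tau(c_{j_1}+c_{j_2})\qquad\text{for all large }j_1<j_2.$$
If $\liminf c_j<\infty$, then $\sum c_j<\infty$. Letting $j_2\to\infty$ shows that the tails of this series decay geometrically. Otherwise $c_j\to\infty$, and the same inequality shows that the partial sums, and hence $c_j$, grow at least geometrically.

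The sets of real $\tau$ for which $c_j$ decays, respectively grows, at least geometrically are disjoint open intervals. Together they cover $\mathbb R\setminus\Sigma$. The first is $(-\infty,k)$, where $k\ge n/2-s>0$ by hypothesis. So either $k=\infty$, or $k\in\Sigma$ and $[u]_R=R^{-k+o(1)}$.

Apply Section 4 with one prescribed atom of mass $1$. Since $\sum s_i\le\bar M^{1+\kappa}$, and only one $N_S$ is unbounded,
$$\Phi(x)\le(K\bar M^{1+\kappa}+1)\log|x|+O(1)\qquad(|x|\to\infty).$$
If $k>K\bar M^{1+\kappa}+1+n/2$, then $U$ is bounded on $\mathbb R^n$. Proposition 10 then gives $\sup U\le\frac12\sup U$, so $u=0$, a contradiction. Hence
$$k\le C(1+M)^{1+\kappa}.$$
This proves the bound in Theorem 2.

In Theorem 1, $k\in\Sigma$ and $k>0$ force $k\ge2$, so $f\in L^2$. For cutoffs $\chi$ supported far from the origin, Sobolev's inequality absorbs $Q$ and gives $\|\nabla(\chi f)\|_2\le C\|f\nabla\chi\|_2$. Thus $f\in H^1$. Finally,
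$$\|\nabla f\|_2=\|Qf\|_2\le C\|Q\|_3\|\nabla f\|_2,$$
so $\|Q\|_3\ge c$. Therefore $k\le C\|Q\|_3^6$. ∎

### Theorem 3

Let $v=u^*$ on $|x|>1$. Extend $v$ and its measure by zero to $B_1$. Then $\|v\|_{L^2(B_2)}\le C$. The image $E^*$ of $E\setminus B_{\theta/4}$ under the inversion satisfies
$$E^*\subset\{2\le|x|\le4/\theta\},\qquad|E^*|\ge c\theta,\qquad|v|\ge\theta^Ce^{-N}\text{ on }E^*.$$

Put $R=8/r$. Prescribe two atoms: $(0,R)$ with mass $1$, and $A_0=(0,1)$ with mass
$$m_0=C_2\big((1+M)\log(1/\theta)+N^{1/(1+\kappa)}\big),$$
where $C_2$ is a large constant. Then $\bar M\le Cm_0$ and $J\le C(1+M)m_0^\kappa$. Add a constant to $\Phi$ so that $\sup_{B_{8/5}}\Phi=0$, and define $U$ using $v$.

*Size of the weight.* The weight $\Phi$ is a sum of terms $g(|x-A|)$ with $0\le\dot g\le c_g$. Each term satisfies
$$g(|y-A|)-g(|x-A|)\le c_g\log\big(1+|x-y|/|x-A|\big).\tag{11}$$
The constants $c_g$ sum to at most $Cm_0^{1+\kappa}$. If the term $Kg_0$ belonging to $A_0$ is omitted, they sum to at most $C(1+M)m_0^\kappa$.

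Averaging (11) over $x\in B_1$ gives
$$\Phi\le Cm_0^{1+\kappa}\log R\quad\text{on }B_{3R}.\tag{12}$$

For a lower bound, take $x\in E^*$ and $y\in B_{8/5}$. Since $s_0(\varrho)\ge cm_0^{1+\kappa}$ for $\varrho\ge1$, the term $Kg_0$ is larger at $x$ than at $y$ by at least $cm_0^{1+\kappa}$. For the other terms use (11). The mean over $E^*$ of $\log(1+8\theta^{-1}/|x-A|)$ is at most $C\log(1/\theta)$, uniformly in $A$. For large $C_2$, Chebyshev's inequality therefore gives
$$\Phi\ge cm_0^{1+\kappa}\quad\text{on at least half of }E^*.$$

Remove from this subset the points with $d(x)<c'(\theta/J)^{1/n}$. For small $c'$, a set of measure at least $c\theta$ remains. It is covered by at most $C\theta^{-C}J$ balls $B(x,d(x)/20)$ centred in it. Thus, with $\mathcal R=\{3/2\le|x|\le R\}$,
$$\sup_{\mathcal R}U\ge c\,\theta^CJ^{-1/2}\exp(cm_0^{1+\kappa}-N).\tag{13}$$

*The maximum principle.* Let $x_0\in\mathcal R$. Proposition 10(a) for the atom $(0,1)$ shows that $\Omega(x_0)\subset\{|x|>1\}$. For the atom $(0,R)$, the second alternative fails at $x_0$, so $\Omega(x_0)\subset B_{2R}$.

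By Proposition 10(b), $\sup_{\mathcal R}U$ is at most the supremum of $U$ over $\{|x|<3/2\}\cup\{R<|x|<2R\}$. The balls defining $U$ on these two sets lie in $B_{8/5}$ and in $\{R/2<|x|<3R\}$, respectively. Using (12),
$$\sup_{\mathcal R}U\le C+R^{Cm_0^{1+\kappa}}\|u\|_{L^2(B_r)} .\tag{14}$$
For large $C_2$, the right side of (13) exceeds the first term of (14) by at least $1$. Hence $\|u\|_{L^2(B_r)}\ge R^{-Cm_0^{1+\kappa}}$, which proves Theorem 3. ∎

## 6. Sharpness

### Schrödinger operators

Let $b_1,\dots,b_{2m}$ be equally spaced, in order, on a unit circle centred at $0$. Let $\Gamma_\epsilon$ be the convolution of $|x|^{2-n}$ with a nonnegative radial mollifier supported in $B_\epsilon$. Put
$$u(x)=\sum_{j=1}^{2m}(-1)^j\Gamma_\epsilon(x-b_j).$$
This function is harmonic outside the balls $B(b_j,\epsilon)$. For small $\epsilon$ we have $|u|\ge c\epsilon^{2-n}$ and $|\Delta u|\le C\epsilon^{-n}$ on these balls. So $\int|\Delta u/u|^{n/2}\le Cm$.

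Rotation by $\pi/m$ changes the sign of $u$. Its expansion at infinity therefore contains no spherical harmonic of degree less than $m$, and $k\ge m+n-2$. This completes Theorem 2. ∎

### Dirac operators

As in Wolff's counterexample [W3], we change the degree of a solution one step at a time, using harmonics concentrated near an equator. We first work with the Pauli matrices $\sigma_j$ and with $\mathbb C^2$-valued functions on $Z$.

Let $\mathcal E_j$ be the eigenspace of $\mathcal A$ with eigenvalue $j\ge0$. With $\zeta=\omega_1+i\omega_2$, it contains $(\zeta^j,0)$ and $(0,\bar\zeta^j)$. By rotation covariance, evaluation at any point maps $\mathcal E_j$ onto $\mathbb C^2$. Since $S^2\times(0,1)$ has dimension $3<4$, Sard's theorem shows the following. For any smooth nowhere vanishing $Y:S^2\to\mathbb C^2$ and almost every $Y'\in\mathcal E_j$, the segment from $Y$ to $Y'$ consists of nowhere vanishing functions.

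A *transition from $\mathcal E_i$ to $\mathcal E_j$* is a smooth function $u$ on $Z$ such that:

- $u=e^{is}Y$ for $s\ll0$ and $u=e^{js}Y'$ for $s\gg0$, where $Y\in\mathcal E_i$ and $Y'\in\mathcal E_j$ vanish nowhere (here $i$ and $j$ are integers);
- $u\ne0$ on the support of $(\partial_s-\mathcal A)u$.

Its *cost* is the integral of $|(\partial_s-\mathcal A)u|^3/|u|^3$ over that support. In Euclidean terms this is $\int|\sigma\cdot\nabla u|^3|u|^{-3}dx$.

Any two nowhere vanishing elements of $\mathcal E_j$ are joined by a smooth path $Y(t)$ of such elements, constant for large $|t|$. Then $e^{js}Y(s/T)$ is a transition between them of cost $O(T^{-2})$, which is as small as we like.

**Lemma 11.** *For every $j\ge0$ there is a transition from $\mathcal E_{j+1}$ to $\mathcal E_j$ of cost at most $C(1+j)^{-1/2}$.*

*Proof.* For bounded $j$, interpolate between $e^{(j+1)s}Y$ and $e^{js}Y'$ with a cutoff, taking $Y'$ generic. So assume $j$ is large.

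Put $X=\mathcal A-j-\frac12$ and $\mathcal L=\partial_s-X$. This is the operator $\partial_s-\mathcal A$ conjugated by $e^{(j+1/2)s}$. It is invertible on $L^2(Z)$, because $|X|\ge\frac12$ and
$$\|\mathcal Lg\|^2=\|\partial_sg\|^2+\|Xg\|^2.$$
Fix a smooth $\chi$ with $\chi=1$ on $s\le2$ and $\chi=0$ on $s\ge3$. Put
$$v_0=\big(\chi(s)e^{s/2}\zeta^{j+1},\ \chi(-s)e^{-s/2}\bar\zeta^j\big),$$
$$f_0=\mathcal Lv_0=\big(\chi'(s)e^{s/2}\zeta^{j+1},\ -\chi'(-s)e^{-s/2}\bar\zeta^j\big).$$

Let $y=\sqrt j\,\omega_3$ and $\varphi=\arg\zeta$. We compute $L^2$ norms with the measure $ds\,dy\,d\varphi=\sqrt j\,ds\,d\omega$. For a large constant $b$, let $f$ be $f_0$ times a smooth cutoff in $y$, with values in $[0,1]$, supported in $|y|<b$ and equal to $1$ on $|y|\le b-1/b$. Since $|\zeta|^j\le e^{-y^2/2}$,
$$\|f_0-f\|+\|\partial_s(f_0-f)\|\le Cb^{-1/2}e^{-b^2/2}.\tag{15}$$

Let $g=\mathcal L^{-1}(f_0-f)$. The operator $\mathcal L$ commutes with $-i\partial_\varphi+\sigma_3/2$. So $g$ contains at most four Fourier modes in $\varphi$, all with frequency at least $j$ in absolute value. Using $-\Delta_{S^2}=\mathcal A^2+\mathcal A$, we obtain
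$$j\big\|(1-\omega_3^2)^{1/2}\partial_yg\big\|^2\le\langle(\mathcal A^2+\mathcal A-j^2)g,g\rangle\le Cj\|Xg\|^2 .$$
The same estimate holds for $\partial_sg$.

For $j\ge j_0(b)$, the $L^2$ norms of $g$, $\partial_sg$, $\partial_yg$ and $\partial_s\partial_yg$ on $|y|\le b+1$ are therefore bounded by a constant times (15). Apply the one-dimensional Sobolev inequality in $s$ and in $y$ to each Fourier mode. This gives
$$|g|\le Cb^{-1/2}e^{-b^2/2}\qquad\text{for }|y|\le b.$$

On $\mathcal K=\{|s|\le3,\ |y|\le b\}$ we have $|v_0|\ge ce^{-b^2/2}$ for $j\ge j_0(b)$. Fix $b$ large. Then $v=v_0-g=\mathcal L^{-1}f$ satisfies $|v|\ge c$ on $\mathcal K\supset\operatorname{supp}f$. Since $|f|\le C$, and $\mathcal K$ has $ds\,d\omega$-measure $Cj^{-1/2}$,
$$\int_{\mathcal K}|f|^3|v|^{-3}\,ds\,d\omega\le Cj^{-1/2}.$$

It remains to arrange the ends. Let $\Pi_j$ be the projection onto $\mathcal E_j$. Expansion in eigenfunctions gives, uniformly in $\omega$,
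$$v=e^{s/2}\big(Y+O(e^{s})\big)\quad(s\to-\infty),\qquad v=e^{-s/2}\big(Y'+O(e^{-s})\big)\quad(s\to+\infty),$$
where $Y=-\int e^{-s/2}\Pi_{j+1}f\,ds$ and $Y'=\int e^{s/2}\Pi_jf\,ds$.

Spherical harmonics are real analytic. So each of the maps $f\mapsto Y$ and $f\mapsto Y'$ is onto when $f$ ranges over smooth functions supported in $\mathcal K$. After an arbitrarily small generic perturbation of $f$, both $Y$ and $Y'$ vanish nowhere. Cutting off the two remainders at large $|s|$ then adds arbitrarily little cost. Multiplying by $e^{(j+1/2)s}$ gives the required transition. ∎

Now concatenate transitions from $\mathcal E_{k-2}$ down to $\mathcal E_0$. To match them, translate in $s$, multiply by constants, and insert cheap transitions within each $\mathcal E_j$. The total cost is at most
$$C\sum_{j<k}(1+j)^{-1/2}\le C\sqrt k .$$
The result is a smooth bounded spinor on $\mathbb R^3$. It has size $\asymp|x|^{k-2}$ near $0$ and equals a constant $\psi_0\ne0$ near infinity. After rescaling, it shows that the power $M^2$ in case (D) of Theorem 3 is optimal.

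Append one more transition, modelled on the Loss–Yau spinor:
$$\chi(s)\psi_0+i\chi(-s)e^{-2s}(\sigma\cdot\omega)\psi_0.$$
It vanishes nowhere and has bounded cost. Let $\psi$ be the Kelvin transform of the resulting spinor. Then $\psi$ is smooth, constant near $0$, and satisfies $|\psi|\asymp|x|^{-k}$ at infinity.

Define $Q_0=-(\sigma\cdot D\psi)\psi^\dagger/|\psi|^2$ on the support of $\sigma\cdot D\psi$, and $Q_0=0$ elsewhere. Then $Q_0\in C_c^\infty$ and $\int|Q_0|^3\le C\sqrt k$. With
$$\alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\qquad Q=\begin{pmatrix}0&Q_0^\dagger\\Q_0&0\end{pmatrix},\qquad f=\begin{pmatrix}\psi\\0\end{pmatrix},$$
the potential $Q$ is Hermitian, $Hf=0$, and $\|Q\|_3^6\le Ck$. This completes Theorem 1. ∎
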